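\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\balpha}{\bm{\alpha}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\e}{{\mathbf{\,e}}}
\newcommand{\eq}{{\mathbf{\,e}}_q}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Kloosterman sums over primes]{Bilinear sums of Kloosterman sums and sums over primes below the $q^{3/4}$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kloosterman sums modulo a large prime $q$, summed over prime arguments $p\le P$, cancel with a power saving for $q^{9/13+\varepsilon}\le P\le q$. Previous estimates require $P\ge q^{3/4+\varepsilon}$. The main ingredient is a new bound on Type-II bilinear sums of Kloosterman sums. When both variables have length $q^{1/2}$, it saves $q^{1/16+o(1)}$. For prime moduli this doubles the exponent $1/32$ of Blomer and Pascadi.
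\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}
Throughout, $q$ is a large prime, and integers are identified with their residues in the field $\F_q$ whenever this is convenient. We write
\[
\e(z)=\exp(2\pi i z), \qquad \eq(z)=\e(z/q),
\]
and study the normalised \emph{Kloosterman sums}
\[
K(t)=q^{-1/2}\sum_{z\in\F_q^*}\eq\left(tz+z^{-1}\right), \qquad t\in\F_q .
\]
They are real, and the Weil bound gives $|K(t)|\le 2$.

Bilinear sums with the kernel $K(mn)$ govern the error terms for several moments of $L$-functions~\cite{BFKMM1,BFKMM2}. They have been estimated by $\ell$-adic cohomology~\cite{FKM1,FKMS,KMS1,KMS2}, by Fourier analysis and counting solutions of congruences~\cite{KSWX,MQW,ShpZha}, and through the group $\mathrm{SL}_2$~\cite{BlPa,Pasc,Shkr}.

A basic test for such estimates is the sum of $K(p)$ over primes $p\le P$. Fouvry, Kowalski and Michel~\cite[Corollary~1.13]{FKM1} obtained a power saving for $P\ge q^{3/4+\varepsilon}$. Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c~\cite[Theorem~1.8]{BFKMM2} sharpened their bound to
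\begin{equation}
\label{eq:BFKMM}
\left|\sum_{p\le P}K(p)\right|\le P^{7/9}q^{1/6+o(1)}, \qquad 2\le P\le q,
\end{equation}
which, as they point out, is nontrivial in exactly the same range. As far as we know, the later progress on bilinear sums has left open whether the exponent $3/4$ can be lowered. Here we lower it to $9/13=0.692\ldots$.

\subsection{Set-up}
Let $a\in\F_q^*$. Reserving the letter $p$ for primes, we put
\[
S_a(P)=\sum_{p\le P}K(ap).
\]
Next, let $\cI,\cJ\subseteq\{1,\ldots,q-1\}$ be intervals consisting of $M$ and $N$ consecutive integers, respectively. Given complex weights $\balpha=(\alpha_m)_{m\in\cI}$ and $\bbeta=(\beta_n)_{n\in\cJ}$, we form the Type-II sum
\[
W_a(\balpha,\bbeta;\cI,\cJ)=\sum_{m\in\cI}\sum_{n\in\cJ}\alpha_m\beta_nK(amn).
\]
We denote the $\ell^1$- and $\ell^2$-norms of weights by $\|\cdot\|_1$ and $\|\cdot\|_2$. Constants implied by $O$, $\ll$ and $\asymp$ may depend on $\varepsilon$, on the integer parameter $r$ and on the order of a derivative. The symbol $o(1)$ refers to $q\to\infty$.

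The Weil bound and orthogonality give what we call the trivial bound,
\begin{equation}
\label{eq:triv}
W_a(\balpha,\bbeta;\cI,\cJ)\ll\|\balpha\|_2\|\bbeta\|_2\min\left\{(MN)^{1/2},q^{1/2}\right\}.
\end{equation}
The completing method, as in~\cite[Theorem~1.17]{FKM1}, gives
\begin{equation}
\label{eq:PV}
|W_a(\balpha,\bbeta;\cI,\cJ)|\le\|\balpha\|_2\|\bbeta\|_2(MN)^{1/2}
\left(\frac{1}{N^{1/2}}+\frac{q^{1/4}}{M^{1/2}}\right)q^{o(1)}.
\end{equation}

The exponent $3/4$ arises as follows. Combinatorial decompositions of $S_a(P)$ produce sums of $K(an_1n_2n_3)$ with all three variables of size $P^{1/3}$. For $P=q^{3/4}$ this corresponds to
\begin{equation}
\label{eq:critical}
M=q^{1/2},\qquad N=q^{1/4},
\end{equation}
where~\eqref{eq:PV} saves nothing. The Type-II bound of Kowalski, Michel and Sawin~\cite{KMS2} stops at the same point, as it needs $MN\ge q^{3/4+\varepsilon}$. So does the bound of Shparlinski and Zhang~\cite{ShpZha} for two unweighted variables, whose product has to exceed $q^{1/2+\varepsilon}$. We therefore look for a Type-II bound that remains nontrivial well below~\eqref{eq:critical}.

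\section{Main results}

\subsection{Bounds of bilinear sums}
Our first result places an additional factor in the second term of~\eqref{eq:PV}.

\begin{thm}
\label{thm:Bilinear}
Fix an integer $r\ge2$. For any intervals $\cI,\cJ\subseteq\{1,\ldots,q-1\}$ of lengths $M$ and $N$, and any complex weights $\balpha$ and $\bbeta$, we have
\[
|W_a(\balpha,\bbeta;\cI,\cJ)|\le\|\balpha\|_2\|\bbeta\|_2(MN)^{1/2}
\left(\frac{1}{N^{1/2}}+\frac{q^{1/4}}{M^{1/2}}\Delta^{1/(4r)}\right)q^{o(1)},
\]
uniformly in $a\in\F_q^*$, where
\[
\Delta=\left(1+\frac MN\right)\left(\frac1{N^{r-1}}+\frac1{q^{1/2}}\right).
\]
\end{thm}

For intervals of equal length we take $r=2$.

\begin{cor}
\label{cor:Balanced}
If $M=N$, then
\[
|W_a(\balpha,\bbeta;\cI,\cJ)|\le\|\balpha\|_2\|\bbeta\|_2
\left(N^{3/8}q^{1/4}+N^{1/2}q^{3/16}\right)q^{o(1)}.
\]
In particular, for $M=N=q^{1/2+o(1)}$ we have
\[
|W_a(\balpha,\bbeta;\cI,\cJ)|\le\|\balpha\|_2\|\bbeta\|_2\,q^{1/2-1/16+o(1)}.
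\]
\end{cor}

\begin{rem}
In place of $1/16$, Kowalski, Michel and Sawin~\cite{KMS1} have $1/64$, and Blomer and Pascadi~\cite[Theorem~1.1]{BlPa} have $1/32$. Corollary~\ref{cor:Balanced} improves on~\eqref{eq:triv} for
\[
q^{2/5+\varepsilon}\le N\le q^{5/8-\varepsilon}.
\]
It is stronger than~\cite[Theorem~1.1]{BlPa} in the whole range $q^{13/28+\varepsilon}\le N\le q^{7/12-\varepsilon}$ where that bound is nontrivial. On the other hand, \cite{BlPa} covers all moduli, and~\cite{KMS2} gives a saving for lengths as short as $M=N=q^{3/8+\varepsilon}$.
\end{rem}

For sums over primes we need the case $r=3$.

\begin{cor}
\label{cor:Unbalanced}
If $N\le M$, then
\begin{align*}
|W_a(\balpha,\bbeta;\cI,\cJ)|&\le\|\balpha\|_2\|\bbeta\|_2(MN)^{1/2}q^{o(1)}\\
&\qquad\times\left(\frac1{N^{1/2}}+\left(\frac{q^3}{M^5N^3}\right)^{1/12}
+\left(\frac{q^{5/2}}{M^5N}\right)^{1/12}\right).
\end{align*}
\end{cor}

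This saves $q^{1/48+o(1)}$ at the point~\eqref{eq:critical}. For $N=q^{1/4}$ it stays nontrivial down to $M=q^{9/20+\varepsilon}$, that is, to $MN=q^{7/10+\varepsilon}$.

\begin{rem}
Theorem~\ref{thm:Bilinear} passes the threshold $M=q^{1/2}$ of~\eqref{eq:PV} even if the second variable is very short. Indeed, let $\varepsilon>0$ be small and let $r\ge1+1/(2\varepsilon)$. Then for $N\asymp q^{\varepsilon}$ and $M\asymp q^{1/2-\varepsilon/(2r)}$ it saves $q^{\varepsilon/(8r^2)+o(1)}$.
\end{rem}

\subsection{Bounds of sums over primes}
Corollary~\ref{cor:Unbalanced} and the identity of Heath-Brown~\cite{HB} lead to the following estimate.

\begin{thm}
\label{thm:Primes}
Uniformly in $a\in\F_q^*$, we have
\[
|S_a(P)|\le q^{o(1)}
\begin{cases}
P^{23/36}q^{1/4}, & \text{if } P\in(q^{9/13},\,q^{3/4}],\\
P^{25/36}q^{5/24}, & \text{if } P\in(q^{3/4},\,q^{15/16}],\\
P^{23/28}q^{5/56}, & \text{if } P\in(q^{15/16},\,q].
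\end{cases}
\]
In particular, for every $\varepsilon>0$ there is $\delta>0$ such that
\[
S_a(P)\ll P^{1-\delta}\qquad\text{for}\quad q^{9/13+\varepsilon}\le P\le q.
\]
\end{thm}

Theorem~\ref{thm:Primes} is also stronger than~\eqref{eq:BFKMM} for all $q^{3/4}\le P\le q$. For example, at $P=q$ the exponent of the saving rises from $1/18$ to $5/56$. It is stronger, too, than the bound $P^{2/3}q^{1/4+o(1)}$ which~\cite[Theorem~1.8]{BFKMM2} gives for sums with a smooth cut-off.

\begin{rem}
One expects cancellation in $S_a(P)$ for all $P\ge q^{\varepsilon}$, and this remains open. Our argument relies on the exact evaluation in Lemma~\ref{lem:Identity} below. Hence, unlike that of~\cite{FKM1}, it does not apply to general trace functions.
\end{rem}

\section{Proof of Theorem~\ref{thm:Bilinear}}

\subsection{Preliminary transformations}
As in the proof of~\eqref{eq:PV}, we apply the Cauchy inequality and complete the sum over $m$. The resulting complete sums are again Kloosterman sums, up to a phase that is linear in each copy of $n$. We merge one copy of $n$ with the dual variable into a single long variable, and we exploit cancellation in the other copy, uniformly in the phase.

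Write $W=W_a(\balpha,\bbeta;\cI,\cJ)$, fix some $m_0\in\cI$ and set
\[
H=\left\lceil \frac{q}{6M}\right\rceil .
\]
Then $H<q$ and $H\asymp q/M$. Consider the Fej\'er kernel
\[
F(x)=\frac1{H^2}\left|\sum_{h=0}^{H-1}\eq(h(x-m_0))\right|^2
=\frac1H\sum_{|h|<H}\left(1-\frac{|h|}{H}\right)\eq(h(x-m_0)).
\]
For $m\in\cI$ and $0\le h\le H-1$ we have $|h(m-m_0)|\le q/6$, so the real part of $\eq(h(m-m_0))$ is at least $1/2$. Thus $F\ge1/4$ on $\cI$, while $F\ge0$ everywhere. By the Cauchy inequality,
\begin{equation}
\label{eq:W and C}
\begin{split}
|W|^2&\le4\|\balpha\|_2^2\sum_{x\in\F_q}F(x)\left|\sum_{n\in\cJ}\beta_nK(anx)\right|^2\\
&\le\frac{4\|\balpha\|_2^2}{H}\sum_{|h|<H}|C(h)|,
\end{split}
\end{equation}
where
\[
C(h)=\sum_{n_1,n_2\in\cJ}\beta_{n_1}\overline{\beta_{n_2}}\sum_{x\in\F_q}K(an_1x)K(an_2x)\eq(hx).
\]

\subsection{Evaluating the complete sums}
The next identity is classical. It is the finite field analogue of Weber's second exponential integral for Bessel functions~\cite[Section~13.31]{Wat}. We include the short proof.

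\begin{lem}
\label{lem:Identity}
For $u,v\in\F_q^*$ and $h\in\F_q$, the sum
\[
\sum_{x\in\F_q}K(ux)K(vx)\eq(hx)
\]
equals $q\mathbf 1_{u=v}-1$ if $h=0$. If $h\ne0$, it equals
\[
q^{1/2}\eq\left(-(u+v)h^{-1}\right)K\left(uvh^{-2}\right)-1.
\]
\end{lem}

\begin{proof}
A change of variable shows that
\begin{equation}
\label{eq:K two param}
K(bc)=q^{-1/2}\sum_{y\in\F_q^*}\eq\left(by+cy^{-1}\right),\qquad b\in\F_q,\ c\in\F_q^*.
\end{equation}
We use this with $b=x$ and $c=u,v$. Summing over $x$, we find that the sum in question equals
\[
\sum_{\substack{y_1,y_2\in\F_q^*\\ y_1+y_2=-h}}\eq\left(uy_1^{-1}+vy_2^{-1}\right).
\]
For $h=0$ we have $y_2=-y_1$, and the claim follows.

For $h\ne0$, the pairs $(y_1,y_2)$ correspond bijectively to the elements $z=y_2/y_1\in\F_q\setminus\{0,-1\}$, through
\[
y_1^{-1}=-h^{-1}(1+z),\qquad y_2^{-1}=-h^{-1}\left(1+z^{-1}\right).
\]
Both right hand sides vanish at the excluded point $z=-1$. Adding and subtracting this term, we obtain
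\[
\eq\left(-(u+v)h^{-1}\right)\sum_{z\in\F_q^*}\eq\left(-uh^{-1}z-vh^{-1}z^{-1}\right)-1,
\]
and it remains to apply~\eqref{eq:K two param} again.
\end{proof}

For $s\in\F_q$ we introduce the maximal function
\[
G(s)=\max_{\vartheta\in\R}\left|\sum_{n\in\cJ}\beta_nK(sn)\e(\vartheta n)\right|.
\]
Since $\|\bbeta\|_1^2\le N\|\bbeta\|_2^2$ and $N<q$, Lemma~\ref{lem:Identity} gives $|C(0)|\le q\|\bbeta\|_2^2$. For $0<|h|<H$ it gives
\begin{align*}
C(h)&=q^{1/2}\sum_{n_2\in\cJ}\overline{\beta_{n_2}}\eq\left(-ah^{-1}n_2\right)\\
&\qquad\times\sum_{n_1\in\cJ}\beta_{n_1}K\left(a^2h^{-2}n_2n_1\right)\eq\left(-ah^{-1}n_1\right)
+O\left(N\|\bbeta\|_2^2\right).
\end{align*}
The sum over $n_1$ is at most $G(a^2h^{-2}n_2)$ in absolute value. Substituting these bounds in~\eqref{eq:W and C}, we arrive at
\begin{equation}
\label{eq:W and T}
|W|^2\ll\|\balpha\|_2^2\left((M+N)\|\bbeta\|_2^2+q^{1/2}H^{-1}T\right),
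\end{equation}
where
\[
T=\sum_{h=1}^H\sum_{n\in\cJ}|\beta_n|\,G\left(a^2h^{-2}n\right).
\]

\subsection{Amplification}
We collect the pairs $(h,n)$ according to the value of $a^2h^{-2}n$ and use the H\"older inequality in the manner of Burgess~\cite{Burg}. For Type-I sums of Sali\'e sums, this step is applied to the ratio of a dual variable and an original one in~\cite[Section~7]{KSSZ} and~\cite[Section~5]{ShpXiao}. Let
\[
\rho(s)=\#\left\{(h,n):~1\le h\le H,\ n\in\cJ,\ a^2h^{-2}n=s\text{ in }\F_q\right\}.
\]
The Cauchy inequality gives
\begin{equation}
\label{eq:T Cauchy}
T^2\le H\|\bbeta\|_2^2\sum_{s\in\F_q}\rho(s)G(s)^2.
\end{equation}
We have $\sum_s\rho(s)=HN$. Writing $\rho=\rho^{1-2/r}\rho^{2/r}$, we deduce from the H\"older inequality that
\begin{equation}
\label{eq:Holder}
\left(\sum_{s\in\F_q}\rho(s)G(s)^2\right)^r\le(HN)^{r-2}\sum_{s\in\F_q}\rho(s)^2\sum_{s\in\F_q}G(s)^{2r}.
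\end{equation}

\begin{lem}
\label{lem:Energy}
We have
\[
\sum_{s\in\F_q}\rho(s)^2\ll\frac{H^2N^2}{q}\left(1+\frac MN\right)(\log q)^2.
\]
\end{lem}

\begin{proof}
The sum counts solutions to $n_1h_2^2\equiv n_2h_1^2\pmod q$ with $n_1,n_2\in\cJ$ and $1\le h_1,h_2\le H$. It therefore equals
\[
\frac1{q-1}\sum_{\chi}\left|\sum_{n\in\cJ}\chi(n)\right|^2\left|\sum_{h=1}^H\chi^2(h)\right|^2,
\]
where $\chi$ runs over the multiplicative characters of $\F_q$. Let $\chi_0$ be the principal character. The two characters with $\chi^2=\chi_0$ contribute $O(H^2N^2/q)$.

For the other characters we use the bound of Ayyad, Cochrane and Zheng~\cite[Theorem~2]{ACZ}: for any integers $A$ and $B\ge1$,
\[
\frac1{q-1}\sum_{\chi\ne\chi_0}\left|\sum_{x=A+1}^{A+B}\chi(x)\right|^4\ll B^2(\log q)^2.
\]
The map $\chi\mapsto\chi^2$ is two-to-one, so by the Cauchy inequality the characters with $\chi^2\ne\chi_0$ contribute $O(HN(\log q)^2)$. Finally, $H\gg q/M$ implies $HN\ll(H^2N^2/q)(M/N)$.
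\end{proof}

\subsection{Application of the Deligne bound}
We need the following consequence of the work of Deligne and Katz. It is~\cite[Corollary~1.6]{FKM2} for the Kloosterman sheaf of rank two, whose required properties are recorded in~\cite[Section~3]{FKM2}.

\begin{lem}
\label{lem:Products}
Let $n_1,\ldots,n_{2r}\in\F_q^*$, and suppose that some value occurs among them an odd number of times. Then
\[
\sum_{s\in\F_q}K(sn_1)\cdots K(sn_{2r})\ll q^{1/2}.
\]
\end{lem}

Such bounds are the standard route to high moments of short weighted sums; see, for example,~\cite{Xi}. What matters here is that the maximum over $\vartheta$ enlarges only the diagonal term of the moment.

\begin{lem}
\label{lem:Moment}
We have
\[
\sum_{s\in\F_q}G(s)^{2r}\ll\|\bbeta\|_2^{2r}\left(qN+q^{1/2}N^r\right).
\]
\end{lem}

\begin{proof}
For any $\vartheta\in\R$,
\[
\left(\sum_{n\in\cJ}\beta_nK(sn)\e(\vartheta n)\right)^r=\sum_k\e(\vartheta k)
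\sum_{\substack{n_1,\ldots,n_r\in\cJ\\ n_1+\cdots+n_r=k}}\ \prod_{i=1}^r\beta_{n_i}K(sn_i),
\]
where the integer $k$ takes at most $rN$ values. The Cauchy inequality in $k$ removes $\vartheta$ and yields
\[
G(s)^{2r}\le rN\sum_k\Biggl|\sum_{\substack{n_1,\ldots,n_r\in\cJ\\ n_1+\cdots+n_r=k}}\ \prod_{i=1}^r\beta_{n_i}K(sn_i)\Biggr|^2.
\]
Expanding the square and summing over $s$, we obtain
\begin{equation}
\label{eq:Moment expand}
\sum_{s\in\F_q}G(s)^{2r}\le rN\sum_{\mathbf n}|\beta_{n_1}\cdots\beta_{n_{2r}}|
\left|\sum_{s\in\F_q}K(sn_1)\cdots K(sn_{2r})\right|,
\end{equation}
where $\mathbf n=(n_1,\ldots,n_{2r})\in\cJ^{2r}$ runs over the solutions to
\[
n_1+\cdots+n_r=n_{r+1}+\cdots+n_{2r}.
\]

Suppose first that every value occurs in $\mathbf n$ an even number of times. Then the indices can be split into $r$ pairs carrying equal entries, and there are $O(1)$ such splittings. Hence the weights $|\beta_{n_1}\cdots\beta_{n_{2r}}|$ of these vectors add up to $O(\|\bbeta\|_2^{2r})$. For each of them the sum over $s$ is $O(q)$, by the Weil bound.

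The elements of $\cJ$ are distinct and nonzero modulo $q$, so Lemma~\ref{lem:Products} applies to all other vectors $\mathbf n$. Their total weight is at most
\[
\int_0^1\left|\sum_{n\in\cJ}|\beta_n|\e(\vartheta n)\right|^{2r}\mathrm d\vartheta
\le\|\bbeta\|_1^{2r-2}\|\bbeta\|_2^2\le N^{r-1}\|\bbeta\|_2^{2r}.
\]
Inserting both contributions in~\eqref{eq:Moment expand} proves the lemma.
\end{proof}

\subsection{Concluding the argument}
By Lemmas~\ref{lem:Energy} and~\ref{lem:Moment}, the right hand side of~\eqref{eq:Holder} is
\[
O\left(H^rN^{2r}\|\bbeta\|_2^{2r}\Delta(\log q)^2\right).
\]
Hence~\eqref{eq:T Cauchy} gives
\[
T\ll HN\|\bbeta\|_2^2\,\Delta^{1/(2r)}(\log q)^{1/r},
\]
and~\eqref{eq:W and T} becomes
\[
|W|^2\ll\|\balpha\|_2^2\|\bbeta\|_2^2\left(M+N+Nq^{1/2}\Delta^{1/(2r)}(\log q)^{1/r}\right).
\]
As $\Delta\ge q^{-1/2}$, the term $N$ is absorbed by the last one. Taking square roots, we obtain Theorem~\ref{thm:Bilinear}.

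\section{Proof of Theorem~\ref{thm:Primes}}

\subsection{Preliminaries}
For $1\le X\le q$ we define
\begin{equation}
\label{eq:D}
D=D(X)=\min\left\{X^{13/36}q^{-1/4},\ X^{11/36}q^{-5/24},\ X^{5/28}q^{-5/56}\right\}.
\end{equation}
The first term is the smallest for $X\le q^{3/4}$, the second for $q^{3/4}\le X\le q^{15/16}$, and the third for $X\ge q^{15/16}$. Thus the theorem asserts that $|S_a(P)|\le PD(P)^{-1}q^{o(1)}$.

Let $\Lambda$ be the von Mangoldt function. The function $X/D(X)$ is increasing and exceeds $X^{1/2}$, so proper prime powers are negligible. By partial summation and a subdivision into $O(\log q)$ intervals, it suffices to prove that
\begin{equation}
\label{eq:Goal}
\left|\sum_{X<n\le3X/2}\Lambda(n)K(an)\right|\le XD^{-1}q^{o(1)},\qquad 1\le X\le q.
\end{equation}
This is trivial if $D<100$. We therefore assume that $D\ge100$, and in particular $X>q^{9/13}$. The third term in~\eqref{eq:D} shows that
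\begin{equation}
\label{eq:D small}
D^{28/5}\le Xq^{-1/2}\le X^{1/2}.
\end{equation}

Choose a smooth function $\Phi$ with $0\le\Phi\le1$ which equals $1$ on $[1,3/2]$, vanishes outside $[1-1/D,3/2+1/D]$, and satisfies $\Phi^{(j)}\ll D^j$ for all $j\ge0$. At the cost of $O(XD^{-1}\log q)$, we may replace the sum in~\eqref{eq:Goal} by
\begin{equation}
\label{eq:Smooth sum}
\sum_{n\ge1}\Lambda(n)\Phi(n/X)K(an).
\end{equation}
The derivatives of $\Phi$ are supported on two intervals of length $1/D$. Integrating by parts at most twice, we get
\[
\widetilde\Phi(t)=\int_0^\infty\Phi(x)x^{it-1}\,\mathrm dx\ll\min\left\{1,|t|^{-1},Dt^{-2}\right\}.
\]
Consequently,
\begin{equation}
\label{eq:Mellin}
\Phi(x)=\frac1{2\pi}\int_{\R}\widetilde\Phi(t)x^{-it}\,\mathrm dt
\qquad\text{with}\qquad\int_{\R}|\widetilde\Phi(t)|\,\mathrm dt\ll\log q.
\end{equation}

Let $Z=(2X)^{1/3}$ and let $\mu_Z$ be the M\"obius function restricted to $[1,Z]$. On the integers $n\le Z^3$, the Heath-Brown identity~\cite{HB} reads
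\[
\Lambda=3\,\mu_Z*\log{}-3\,\mu_Z*\mu_Z*1*\log{}+\mu_Z*\mu_Z*\mu_Z*1*1*\log,
\]
where $*$ is the Dirichlet convolution. Fix a smooth function $\omega$ supported in $[1/2,2]$ with $\sum_{\nu\ge0}\omega(x/2^\nu)=1$ for $x\ge1$. We insert the identity in~\eqref{eq:Smooth sum} and apply this partition of unity to each variable. This expresses~\eqref{eq:Smooth sum} as a linear combination, with bounded coefficients, of $O((\log q)^6)$ sums
\[
\Sigma=\sum_{n_1,\ldots,n_k\ge1}\gamma_1(n_1)\cdots\gamma_k(n_k)\,
\Phi\left(\frac{n_1\cdots n_k}{X}\right)K(an_1\cdots n_k).
\]
Here $k\le6$, and
\begin{itemize}
\item each $\gamma_i(n)$ is the product of $\omega(n/N_i)$ and one of $\mu_Z(n)$, $1$, $\log n$;
\item the numbers $N_i\ge1$ are powers of $2$, and $Q=N_1\cdots N_k$ satisfies $2^{-7}X\le Q\le2^7X$.
\end{itemize}
It remains to show that each of these sums satisfies
\begin{equation}
\label{eq:Goal Sigma}
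|\Sigma|\le XD^{-1}q^{o(1)}.
\end{equation}

We set
\[
L=\max\left\{D^4,\,6X^{1/3}\right\}
\]
and note that $L\le6X^{5/14}$ by~\eqref{eq:D small}. We distinguish two cases, according to whether some subproduct of $N_1,\ldots,N_k$ lies in $[D^2,L]$.

\subsection{A subproduct of medium size}
Suppose that for some set $\cA\subseteq\{1,\ldots,k\}$ we have
\[
R=\prod_{i\in\cA}N_i\in[D^2,L].
\]
We group the variables into $n=\prod_{i\in\cA}n_i$ and $m=\prod_{i\notin\cA}n_i$. Then $n\le N$ and $m\le M$, where
\[
N=2^6R,\qquad M=2^6Q/R.
\]
Since $D\ge100$, we have $M\le2^{13}X/D^2<q$. Moreover, $N\ll X^{5/14}$ and $M\gg X^{9/14}$, so $N\le M$ for large $q$.

We separate $m$ and $n$ in $\Phi(mn/X)$ by~\eqref{eq:Mellin}, losing a factor $O(\log q)$. For each $t$ this leaves a Type-II sum over $\cI=\{1,\ldots,M\}$ and $\cJ=\{1,\ldots,N\}$. By the divisor bound, its weights are at most $q^{o(1)}$ in absolute value. As $N\asymp R$ and $M\asymp X/R$, Corollary~\ref{cor:Unbalanced} gives
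\[
|\Sigma|\le X\left(\frac1{R^{1/2}}+\left(\frac{q^3R^2}{X^5}\right)^{1/12}
+\left(\frac{q^{5/2}R^4}{X^5}\right)^{1/12}\right)q^{o(1)}.
\]
We have $R^{-1/2}\le D^{-1}$ and $R\le L$. Hence~\eqref{eq:Goal Sigma} follows once we verify that
\begin{equation}
\label{eq:Check}
q^3L^2D^{12}\ll X^5\qquad\text{and}\qquad q^{5/2}L^4D^{12}\ll X^5.
\end{equation}

If $L=6X^{1/3}$, both inequalities hold because the first two terms in~\eqref{eq:D} give
\[
D^{12}\le X^{13/3}q^{-3}\qquad\text{and}\qquad D^{12}\le X^{11/3}q^{-5/2}.
\]

If $L=D^4$, the second inequality in~\eqref{eq:Check} reads $D^{28}\ll X^5q^{-5/2}$, which follows from~\eqref{eq:D small}. In this case we also have
\[
X^{1/3}\le D^4\le X^{13/9}q^{-1},
\]
whence $X\ge q^{9/10}$ and $L\ge q^{3/10}$. Therefore $q^3L^2\le q^{5/2}L^4$, and the first inequality in~\eqref{eq:Check} follows from the second.

\subsection{No subproduct of medium size}
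Here we use the smooth form of the bound of Shparlinski and Zhang~\cite{ShpZha}, given in~\cite[Proposition~1.2]{BFKMM2}.

\begin{lem}
\label{lem:Smooth}
Let $D\ge1$, and let $\Phi_1,\Phi_2,\Phi_3$ be smooth functions supported in $[1/2,2]$ with $\Phi_i^{(j)}\ll D^j$ for all $j\ge0$. Then for any $U,V,Y\ge1$, $b\in\F_q^*$ and $\varepsilon>0$,
\[
\sum_{u,v\ge1}\Phi_1\left(\frac uU\right)\Phi_2\left(\frac vV\right)\Phi_3\left(\frac{uv}Y\right)K(buv)
\ll(qD)^{\varepsilon}D^2\left(q^{1/2}+\frac{UV}{q^{1/2}}\right).
\]
\end{lem}

Suppose that no subproduct of $N_1,\ldots,N_k$ lies in $[D^2,L]$. Then each $N_i$ is either \emph{small}, meaning $N_i<D^2$, or \emph{large}, meaning $N_i>L$.

The product of all small $N_i$ is less than $D^2$. Indeed, if we multiplied them one at a time, the first partial product to reach $D^2$ would be less than $D^4\le L$, which is excluded. Since $Q\gg X$, we see from~\eqref{eq:D small} that at least one $N_i$ is large. Since $L^3\ge216X>Q$, at most two are large.

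If $N_i$ is large, then $N_i/2>Z$. So, unless $\Sigma=0$, the weight $\gamma_i(n)$ is $\omega(n/N_i)$ or $\omega(n/N_i)\log n$. After division by $\log q$, it has the form allowed in Lemma~\ref{lem:Smooth}. If only one $N_i$ is large, we introduce an additional variable $v$ with weight $\omega(v)$ and treat it as a second large variable. This leaves $\Sigma$ unchanged, because $\omega(1)=1$ and $\omega$ vanishes at all other positive integers.

Now fix the small variables, for which there are $O(D^2)$ choices, each of weight $O(\log q)$. Their product $\ell$ is $O(D^2)$, so $1\le\ell<X\le q$ by~\eqref{eq:D small}. We apply Lemma~\ref{lem:Smooth} to the two remaining variables, with
\[
b=a\ell,\qquad Y=X/\ell,\qquad \Phi_3=\Phi,\qquad UV\ll X\le q.
\]
Summing over the small variables, we obtain
\[
|\Sigma|\le D^4q^{1/2+o(1)}.
\]
By~\eqref{eq:D small} we have $D^5\le Xq^{-1/2}$, so~\eqref{eq:Goal Sigma} holds in this case too. This proves~\eqref{eq:Goal}, and with it Theorem~\ref{thm:Primes}.

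\begin{thebibliography}{99}

\bibitem{ACZ} A. Ayyad, T. Cochrane and Z. Zheng,
`The congruence $x_1x_2\equiv x_3x_4 \pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums',
\emph{J. Number Theory} \textbf{59} (1996), 398--413.

\bibitem{BFKMM1} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c,
`On moments of twisted $L$-functions',
\emph{Amer. J. Math.} \textbf{139} (2017), 707--768.

\bibitem{BFKMM2} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c,
`Some applications of smooth bilinear forms with Kloosterman sums',
\emph{Proc. Steklov Inst. Math.} \textbf{296} (2017), 18--29; arXiv:1604.07664.

\bibitem{BlPa} V. Blomer and A. Pascadi,
`Bilinear forms with Kloosterman sums via quadratic characters',
Preprint, 2026, arXiv:2607.24311.

\bibitem{Burg} D. A. Burgess,
`On character sums and primitive roots',
\emph{Proc. London Math. Soc.} \textbf{12} (1962), 179--192.

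\bibitem{FKM1} \'E. Fouvry, E. Kowalski and Ph. Michel,
`Algebraic trace functions over the primes',
\emph{Duke Math. J.} \textbf{163} (2014), 1683--1736.

\bibitem{FKM2} \'E. Fouvry, E. Kowalski and Ph. Michel,
`A study in sums of products',
\emph{Philos. Trans. Roy. Soc. A} \textbf{373} (2015), 20140309; arXiv:1405.2293.

\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel and W. Sawin,
`Bilinear forms with trace functions', Preprint, 2025.

\bibitem{HB} D. R. Heath-Brown,
`Prime numbers in short intervals and a generalized Vaughan identity',
\emph{Canad. J. Math.} \textbf{34} (1982), 1365--1377.

\bibitem{KSSZ} B. Kerr, I. D. Shkredov, I. E. Shparlinski and A. Zaharescu,
`Energy bounds for modular roots and their applications', arXiv:2103.09405.

\bibitem{KSWX} B. Kerr, I. E. Shparlinski, X. Wu and P. Xi,
`Bounds on bilinear forms with Kloosterman sums',
\emph{J. London Math. Soc.} \textbf{108} (2023), 578--621.

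\bibitem{KMS1} E. Kowalski, Ph. Michel and W. Sawin,
`Bilinear forms with Kloosterman sums and applications',
\emph{Ann. of Math.} \textbf{186} (2017), 413--500.

\bibitem{KMS2} E. Kowalski, Ph. Michel and W. Sawin,
`Stratification and averaging for exponential sums: bilinear forms with generalized Kloosterman sums',
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{21} (2020), 1453--1530.

\bibitem{MQW} D. Mili\'cevi\'c, X. Qin and X. Wu,
`Bilinear forms with Kloosterman sums and moments of twisted $L$-functions',
Preprint, 2025, arXiv:2511.07550.

\bibitem{Pasc} A. Pascadi,
`Non-abelian amplification and bilinear forms with Kloosterman sums', Preprint, 2025.

\bibitem{Shkr} I. D. Shkredov,
`Modular hyperbolas and bilinear forms of Kloosterman sums',
\emph{J. Number Theory} \textbf{220} (2021), 182--211.

\bibitem{ShpXiao} I. E. Shparlinski and Y. Xiao,
`Shifted bilinear sums of Sali\'e sums and the distribution of modular square roots of shifted primes',
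Preprint, 2026.

\bibitem{ShpZha} I. E. Shparlinski and T. P. Zhang,
`Cancellations amongst Kloosterman sums',
\emph{Acta Arith.} \textbf{176} (2016), 201--210.

\bibitem{Wat} G. N. Watson,
\emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge Univ. Press, 1944.

\bibitem{Xi} P. Xi,
`Bilinear forms with trace functions over arbitrary sets and applications to Sato--Tate',
\emph{Sci. China Math.} \textbf{66} (2023), 2819--2834.

\end{thebibliography}

\end{document}
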